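\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\oM{{\overline{\cal M}}}
\def\CP{{{\mathbb C}{\rm P}}}
\def\Aut{{\rm Aut}}
\def\tr{\mathop{\rm tr}}
\def\odd{{\rm odd}}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}
\def\bq{{\mathbf q}}
\def\be{{\mathbf e}}
\def\cS{{\cal S}}
\def\Gr{{\rm Gr}}
\def\hN{{\widehat N}}
\def\qed{{\hfill $\diamondsuit$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
}

\title{Ramified coverings of the sphere and the minimal models
of 2-dimensional gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The preimage of the equator cuts a ramified covering of the sphere
into regions. We colour these regions by the vertices of a graph,
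compute the generating series of coloured coverings in every genus,
and find their asymptotics as the number of sheets grows.

For a Dynkin diagram of type $A$, $D$ or $E$, we prove that the leading
coefficients form the string solution of the Drinfeld--Sokolov
hierarchy of the same type. This holds in all genera, for the free
energy and for all correlators of the colours. The string equation of
every unitary minimal model coupled to gravity is thus obtained from
an enumeration of coverings with positive weights, as Zvonkine
obtained the Painlev\'e~I equation for pure gravity. The result extends
to all finite Coxeter groups. Other graphs give the
Knizhnik--Polyakov--Zamolodchikov exponents for every central charge
in $(-2,1]$, and a phase with string susceptibility $1/3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f:C\to\CP^1$ be a connected $n$-sheeted covering of genus $g$
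with simple ramification points, none of them on the equator. Call
the components of the preimage of the equator {\em ovals}, and the
components of its complement {\em regions}. A region is {\em plain}
if $f$ is injective on it.

Zvonkine~\cite{Zvonkine} proposed coverings with many sheets as a
model of 2-dimensional gravity. He proved that their normalized number
grows as $e^nn^{\frac52(g-1)-1}$ and, with Lando, that the
constants in these asymptotics solve the Painlev\'e~I equation. This
is gravity without matter, of central charge $0$. Our aim is to show
that colouring the regions produces all the unitary minimal models.

Fix a finite connected bipartite graph $\Delta$ with vertex set
$I=I_+\sqcup I_-$, $r=|I|\geq2$, and positive weights on its edges.
Let $A$ be its weighted adjacency matrix, $x$ the largest eigenvalue
of $A$, and $S$ the positive eigenvector with $\sum S_i^2=2$. Fix
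also a number $\lambda\geq0$.

\begin{definition}
A {\em colouring} assigns an element of $I_+$ to each northern region
and an element of $I_-$ to each southern one. Its weight is the
product of the following factors: $A_{ij}$ for an oval between the
colours $i$ and $j$; $S_i^{2-2g'-k'}$ for a region of colour $i$ and
genus $g'$ bounded by $k'$ ovals; and $1+\lambda$ for a plain region.
Let ${\rm wt}(f)$ be the total weight of the colourings of $f$. Set
$$
Z_{g,n}=\sum_{c_++c_-=2n+2g-2}\frac1{c_+!\,c_-!}
\sum_f\frac{{\rm wt}(f)}{|\Aut f|},
\qquad H_g(q)=\sum_{n\geq1}Z_{g,n}q^n,
$$
where $f$ runs over the coverings ramified at $c_+$ given northern
points and $c_-$ given southern points.
\end{definition}

If $\Delta$ is one edge of weight $x$ and $\lambda=0$, the weight of
a covering is $x$ to the number of ovals. For $x=1$ this is
Zvonkine's model on a sphere of area~$2$.

\begin{definition}
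Let $\chi_1,\dots,\chi_k$ be eigenvectors of $A$. The {\em
correlators} $Z_{g,n}[\chi_1,\dots,\chi_k]$ and their generating
series $H_g[\chi_1,\dots,\chi_k]$ count in the same way coverings with
$k$ numbered {\em marks}. A mark is a preimage of the north or south
pole, and marks may coincide. The $j$th mark gives a factor
$(\chi_j)_i/S_i$ if its region has colour~$i$. A marked region is not
counted as plain.
\end{definition}

\paragraph{SECTION~\ref{Sec:G}} studies a family of power series
built from the Cauchy matrix $1/(b+c)$. They take the place of the
algebra $\cal A$ of~\cite{Zvonkine}.

\paragraph{SECTION~\ref{Sec:count}} expresses the generating series
through them, and deduces the following asymptotics.

\begin{theorem}\label{Thm:asym}
Suppose that $x=2\cos(\pi/h)$ with a real $h>2$. There is
$\lambda_c>0$, depending only on $x$, with the following property.
Put $p=h-1$ if $0\leq\lambda<\lambda_c$ (the dense phase) and $p=h$ if
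$\lambda=\lambda_c$ (the dilute phase). Then for every $g\geq0$
$$
Z_{g,n}\sim C_g\,q_c^{-n}\,n^{(2+\frac1p)(g-1)-1},
\qquad n\to\infty,
$$
where $C_g>0$ and $q_c$ depends only on $x$ and $\lambda$.
\end{theorem}

This is the exponent predicted by the KPZ formula~\cite{KPZ,DK} for
the central charge $1-6/(p(p+1))$, which here takes every value in
$(-2,1)$.

\paragraph{SECTION~\ref{Sec:DS}} identifies the constants and contains
our main result. Let $\Delta$ be the graph of a finite irreducible
Coxeter group $W$, so that $2-A$ is the Gram matrix of the simple
roots of square length $2$. Then $h$ is the Coxeter number. The matrix
$A$ has a basis of eigenvectors $\chi_1,\dots,\chi_r$ with eigenvalues
$2\cos(\pi m_j/h)$, where $1=m_1\leq\dots\leq m_r=h-1$ are the
exponents of $W$.

The orbit space of $W$ is a Frobenius manifold, with unit $\one$. Let
$F_g({\mathbf t})$ be its genus $g$ descendant potential in the sense
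of Givental~\cite{Givental}. Here ${\mathbf t}=\sum t^j_d\,\phi_j\psi^d$,
and $\phi_j$ is a homogeneous flat vector field corresponding to $m_j$.
In types $A$, $D$, $E$ the series $\exp\sum\hbar^{2g-2}F_g$ is the tau
function of the Drinfeld--Sokolov hierarchy that satisfies the string
equation~\cite{GM,FGM,LRZ}. It is the generating series of Witten's
$h$-spin numbers and of their analogues~\cite{FSZ,FJR}.

\begin{theorem}\label{Thm:DS}
Let $\Delta$ be the graph of $W$ and $0\leq\lambda\leq\lambda_c$. There
are a choice of the basis $\phi_j$, nonzero constants $k_0,k_1$, and a
simultaneous analytic continuation of all the $F_g$ to the half-line
$$
{\mathbf t}-\psi\one=k_0\,y\,\phi_1+
\begin{cases}k_1\,\psi\,\phi_r&\text{if }\lambda<\lambda_c,\\
k_1\,\psi^2\phi_1&\text{if }\lambda=\lambda_c,\end{cases}
\qquad y>0,
$$
on which the following holds.

{\rm(a)} For every $g\geq0$, with $\gamma=(2+\frac1p)(g-1)$,
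$$
-\frac{d^3F_g}{dy^3}=C_g\,\Gamma(\gamma+3)\,y^{-\gamma-3}.
$$

{\rm(b)} Let $2g-2+k>0$ and
$\gamma=(2+\frac1p)(g-1)+\sum_{l=1}^k\bigl(1-\frac{m_{j_l}-1}{2p}\bigr)$.
Then, with the same constant $C$ in both formulas,
$$
\frac{\partial^kF_g}{\partial t_0^{j_1}\cdots\partial t_0^{j_k}}
=C\,y^{-\gamma},\qquad
Z_{g,n}[\chi_{j_1},\dots,\chi_{j_k}]
=\Bigl(\frac C{\Gamma(\gamma)}+o(1)\Bigr)\,q_c^{-n}\,n^{\gamma-1}.
$$
\end{theorem}

The hierarchy and the string equation hold order by order in $\hbar$,
so they survive analytic continuation. In type $A_{h-1}$ the two
half-lines give Douglas's equation $[P,Q]={\rm const}$ for operators of
orders $h-1,h$ and $h,h+1$. The unitary minimal models are classified
by pairs formed by a Dynkin diagram with Coxeter number $h$ and one of
the diagrams $A_{h-2}$, $A_h$~\cite{CIZ}. Each of them therefore occurs in
Theorem~\ref{Thm:DS}. The statement is made genus by genus; we do not
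study limits of the coverings as random surfaces.

Much of this picture was found by physicists. The weights of the
colours are Pasquier's~\cite{Pasquier}. Kostov~\cite{Kostov} put them on
random lattices, found the two phases, and wrote the partition
function as a sum over Feynman graphs whose vertices are the regions.
We borrow this decomposition from him, together with the removal of
trees. The description of minimal models by string equations was
proposed by Douglas~\cite{Douglas}, and beyond type $A$ by Di~Francesco
and Kutasov~\cite{DFK}; see~\cite{RUW,AN} for recent work on the types
$D$ and $E$. For loop models on maps, the critical exponents have been
computed in every genus~\cite{BE,BG}. The model studied here and its
solution appear to be new. Apart from individual models of low rank,
we know of no earlier proof that Pasquier's models, on any kind of
random surface, yield the Drinfeld--Sokolov string solutions in all
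genera.

The proof rests on two identities for Cauchy chains. One of them
gives the sum over regions the shape of Givental's formula. The other
turns, in the limit, into the homogeneity equation for the $R$-matrix.
The relevant point of the Frobenius manifold lies on the Coxeter plane.

\paragraph{SECTION~\ref{Sec:barrier}} treats the remaining graphs.

\begin{theorem}\label{Thm:barrier}
Let $\lambda=0$. There are $q_c>0$ and $C_g>0$ such that, for all
$g\geq0$,
$$
Z_{g,n}\sim C_g\,q_c^{-n}\times
\begin{cases}n^{2g-3}(\ln n)^{2g-2}&\text{if }x=2,\\
n^{\frac53(g-1)-1}&\text{if }x>2.\end{cases}
$$
\end{theorem}

\paragraph{Notation.} The following symbols keep their meaning in all
sections.

\medskip\noindent
\begin{tabular}{lp{27em}}
$b,c$ & Degrees of ovals. A function of $b$, such as $1$ or $b^{-1}$,
is viewed as a sequence indexed by $b\geq1$.\\
$\delta$ & The sequence $(1,0,0,\dots)$.\\
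$w_b$ & The number $b\,(b^be^{-b}/b!)^2$. By Stirling's formula,
$e^{-1/(6b)}\leq2\pi w_b\leq e^{-1/(7b)}$.\\
$D$ & The operator $q\,d/dq$.\\
$\sigma$ & The diagonal matrix equal to $\pm1$ on $I_\pm$. Thus
$\sigma A\sigma=-A$.\\
$a,\alpha$ & For $x\leq2$, the matrix $\frac1\pi\arcsin\frac A2$ and
the number $\frac1\pi\arcsin\frac x2=\frac12-\frac1h$.
\end{tabular}

\section{Cauchy chains}\label{Sec:G}

\subsection{Two identities}

\begin{definition}
For two sequences $f_1,f_2$, let
$$
G_A(f_1,f_2)=\sum_{l\geq1}A^l\sum_{b_1,\dots,b_l\geq1}
\frac{f_1(b_1)\,f_2(b_l)\prod_jw_{b_j}z^{b_j}}
{(b_1+b_2)\cdots(b_{l-1}+b_l)}.
$$
This is a power series in $z$, symmetric in $f_1,f_2$. We also use it
with $A$ replaced by $-A$ or by a real number $t$. The superscript
``odd'' denotes the part with odd $l$. Put
\begin{gather*}
N_t=1+G_t(1,b^{-1}),\qquad N=N_x,\\
E=G_x(b^{-1},\delta),\qquad Q=-G_{-x}(b^{-1},\delta),\qquad
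B=-G_{-x}(b^{-1},b^{-1}).
\end{gather*}
\end{definition}

A dot stands for $z\,d/dz$.

\begin{proposition}
We have
\begin{gather}
2\dot G_A(f_1,f_2)=G_A(bf_1,f_2)+G_A(f_1,bf_2)+G_A(f_1,1)\,G_A(1,f_2),
\label{Eq:I}\\
G_A(bf_1,f_2)+G_{-A}(f_1,bf_2)+G_{-A}(f_1,1)\,G_A(1,f_2)=0.
\label{Eq:II}
\end{gather}
\end{proposition}

\paragraph{Proof.} Multiply the general term of $G_A$ by the
equalities
$$
2\sum_jb_j=b_1+b_l+\sum_{j<l}(b_j+b_{j+1}),\qquad
b_1+(-1)^lb_l+\sum_{j<l}(-1)^j(b_j+b_{j+1})=0.
$$
A factor $b_j+b_{j+1}$ cuts the chain in two. \qed

\bigskip

Take $f_1=b^{-1}$ and $f_2=b^{-1}$ or $\delta$ in~(\ref{Eq:II}). This
gives
\begin{equation}\label{Eq:alg}
N_tN_{-t}=1,\qquad G_x(1,\delta)=NQ,\qquad G_{-x}(1,\delta)=-E/N.
\end{equation}
With $f_2=b^j$ we get
\begin{equation}\label{Eq:leg}
G_t(b^{-1},b^{j+1})=-N_t\,G_{-t}(1,b^j).
\end{equation}
Identity~(\ref{Eq:I}) now yields
\begin{equation}\label{Eq:der}
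\begin{gathered}
\dot N_t=N_t\,G^\odd_t(1,1),\qquad 2\dot B=1-N^{-2},\\
2\dot E=E+N^2Q,\qquad 2\dot Q=Q+EN^{-2}.
\end{gathered}
\end{equation}

\subsection{The point $z=1$}

Write $z=e^{-\eps}$. Limits as $\eps\to0$ are understood to be uniform
in every sector $|\arg\eps|\leq\vartheta<\pi/2$. By Cauchy's formula,
asymptotics of this kind can be differentiated. Put
$$
\Pi_l(s)=\frac{e^{-s_1-\dots-s_l}}{(s_1+s_2)\cdots(s_{l-1}+s_l)},
\qquad
V_{jk}(A)=\sum_{l\geq1}\Bigl(\frac A{2\pi}\Bigr)^l
\int_{{\mathbb R}_+^l}s_1^js_l^k\,\Pi_l(s)\,ds.
$$

\begin{proposition}\label{Prop:limit}
Let $x\leq2$. For sequences of polynomial growth the series $G_A$
converge in the unit disc. For $j,k\geq0$,
$$
\eps^{j+k+1}G_A(b^j,b^k)\to V_{jk}(A),\qquad\text{and}\qquad
V_{00}^\odd(A)=a.
$$
If $x<2$, then moreover $E,Q,B$ are continuous on the closed disc, and
for $|t|\leq x$ the function $\eps^{\frac1\pi\arcsin\frac t2}N_t$ has a
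positive limit.
\end{proposition}

\paragraph{Proof.} By cyclic symmetry,
$$
\int\Pi_l=\frac2l\int\frac{(\sum s_j)\,e^{-\sum s_j}\,ds}
{(s_1+s_2)\cdots(s_l+s_1)}.
$$
Pass to the variables $\ln s_j$ and integrate out their common shift.
What remains is the $l$-fold convolution of $1/(2\cosh\frac\xi2)$ at
$0$. The Fourier transform of this function is $\pi/\cosh\pi\xi$, so
$$
(2\pi)^{-l}\int\Pi_l=\frac1{\pi l}\int_{\mathbb R}
\frac{d\xi}{(2\cosh\pi\xi)^l}=O(2^{-l}l^{-3/2}).
$$
Hence $V_{00}^\odd(t)=\frac1\pi\int{\rm artanh}\frac t{2\cosh\pi\xi}\,d\xi
=\frac1\pi\arcsin\frac t2$; the last equality is checked by
differentiating in $t$.

Let $0<\eps\leq1$. The coefficient of $A^l$ in
$\eps^{j+k+1}G_A(b^j,b^k)$ is the integral of
$s_1^js_l^k\,\Pi_l\prod w_{s_i/\eps}$ with each $s_i$ rounded up to a
multiple of $\eps$. The integrand is at most
$(2\pi)^{-l}(1+\sum s_i)^{j+k}\,\Pi_l(s)$. By homogeneity, the integral of
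this bound is $(2\pi)^{-l}\int\Pi_l$ times a constant independent of
$l$. This proves convergence in the disc, and dominated convergence
gives the limit for real $\eps$. The coefficients are nonnegative, so
the same functions are bounded in sectors, and Vitali's theorem
extends the limit there.

Now let $x<2$. The matrix $1/(b+c)$ has norm $\pi$ on $\ell^2$
(Hilbert's inequality), and $b^{-1},\delta\in\ell^2$. So $E,Q,B$
converge absolutely for $|z|=1$.

For the last claim we need a rate when $j=k=0$. The coefficient of
$(A/2\pi)^l$ in $\eps G_A(1,1)$ is at most $\int\Pi_l$. Rounding down
and using $2\pi w_b\geq1-\frac1{b+1}$, we see that it is at least
$$
\int\Pi_l\prod_i\Bigl(1-\frac\eps{s_i}\Bigr)_+\;\geq\;
\int\Pi_l-\eps^\tau\sum_i\int s_i^{-\tau}\,\Pi_l,\qquad0<\tau<1.
$$
The kernel $1/(s+s')$ has norm $\pi/\cos\frac{\pi\tau}2$ on
$L^2(s^{-\tau}ds)$. Therefore
$\int s_i^{-\tau}\Pi_l\leq\Gamma(1-\tau)(\pi/\cos\frac{\pi\tau}2)^{l-1}$.
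If $x<2\cos\frac{\pi\tau}2$ we can sum over $l$, and obtain
$\eps G_t^\odd(1,1)=\frac1\pi\arcsin\frac t2+O(\eps^\tau)$. It remains to
integrate the equation~(\ref{Eq:der}) for $N_t$, first along the real
axis and then along arcs $|\eps|={\rm const}$. \qed

\bigskip

Put $\rho_0=1$ and $\rho_{j+1}(A)=-V_{0j}(A)$.

\begin{proposition}\label{Prop:V}
For $j,k\geq0$,
$$
\sigma V_{j+1,k}+V_{j,k+1}\,\sigma+V_{j0}\,\sigma\,V_{0k}=0,\qquad
\rho_{j+1}^\odd=(j-a)\,\rho_j.
$$
\end{proposition}

\paragraph{Proof.} The first equality is the limit of~(\ref{Eq:II}).
The second one is known for $j=0$. Subtracting~(\ref{Eq:II})
from~(\ref{Eq:I}) with $f_1=1$, $f_2=b^j$ and taking the limit, we get
$(j+1)V_{0j}=V_{0,j+1}^\odd+aV_{0j}$, which gives the other cases. \qed

\section{Counting coloured coverings}\label{Sec:count}

\subsection{Cutting along the equator}

Let $\mathbb E$ be the Hodge bundle, and set
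$$
P_{g,k}(b_1,\dots,b_k)=\int_{\oM_{g,k}}
\frac{c({\mathbb E}^*)}{\prod(1-b_j\psi_j)},\qquad
P_{0,1}=\frac1{b_1^2},\qquad P_{0,2}=\frac1{b_1+b_2}.
$$
Consider connected simple coverings of a disc, of genus $g$, with
numbered boundary circles of degrees $b_1,\dots,b_k$. By the ELSV
formula~\cite{ELSV}, their weighted number divided by the factorial of
the number of ramification points is $P_{g,k}\prod b_j^{b_j}/b_j!$.

Two circles of degree $b$ can be glued in $b$ ways. Hence $H_g$ is a
sum over connected graphs of total genus $g$, with weights $1/|\Aut|$,
whose vertices are the regions and whose edges are the ovals. An edge
of degree $b$ contributes $A_{ij}w_b(e^2q)^b$. A vertex contributes
$S_i^{2-2g'-k'}P_{g',k'}$, with $P_{0,1}$ replaced by
$P_{0,1}+\lambda\delta$. The string equation
\begin{equation}\label{Eq:string}
P_{g,k+1}(b_1,\dots,b_k,0)=(b_1+\dots+b_k)\,P_{g,k}(b_1,\dots,b_k)
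\end{equation}
holds also for $(g,k)=(0,1),(0,2)$. It shows that a mark acts as a leg
of degree $0$ with the factor $(\chi_j)_i$.

\subsection{Trees}

Consider trees with unmarked vertices of genus $0$, attached to a
vertex of colour $i$ by an edge of degree $b$. Let $\theta_b(q)$ be
their total weight, including the factor $S_i^{-1}$ that the edge
brings to this vertex. Since $\sum_jA_{ij}S_j/S_i=x$, induction on the
tree shows that $\theta_b$ does not depend on $i$. Put
$$
\widetilde P_{g,k}(b_1,\dots,b_k)=\sum_l\frac1{l!}\sum_{c_1,\dots,c_l}
P_{g,k+l}(b_1,\dots,b_k,c_1,\dots,c_l)\,\theta_{c_1}\cdots\theta_{c_l}.
$$
Then
\begin{equation}\label{Eq:theta}
\theta_b=x\,w_b\,(e^2q)^b\bigl(\widetilde P_{0,1}(b)+\lambda\delta_b\bigr).
\end{equation}
Define power series in $q$ by $u(0)=0$ and
\begin{gather*}
u=\sum\theta_be^{bu},\qquad M_b=b\,\theta_be^{bu},\qquad X=1-\sum M_b,\\
z=q\,e^{2+2u},\qquad\kappa=\lambda e^{-u}.
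\end{gather*}
The series $u$, $M_b$ and $z$ have nonnegative coefficients. The next
statement is a version of Kazarian's formula
in~\cite[Section~3.2]{Zvonkine}.

\begin{proposition}\label{Prop:dress}
Let ${\cal T}(\psi)=X^{-1}\sum_{d\geq2}\psi^d\sum_bM_b\,b^{d-1}$. For
$2g-2+k>0$,
$$
\widetilde P_{g,k}=e^{u\sum b_j}X^{2-2g-k}\sum_l\frac1{l!}
\int_{\oM_{g,k+l}}\frac{c({\mathbb E}^*)\,
{\cal T}(\psi_{k+1})\cdots{\cal T}(\psi_{k+l})}
{\prod_{j\leq k}(1-b_j\psi_j)}.
$$
Moreover,
$$
\widetilde P_{0,1}(b)=\frac{e^{bu}}b\Bigl(\frac1b-\sum_c\frac{M_c}{b+c}\Bigr),
\quad\widetilde P_{0,2}(b,c)=\frac{e^{(b+c)u}}{b+c},\quad
\widetilde P_{1,0}=-\frac{\ln X+u}{24}.
$$
\end{proposition}

\paragraph{Proof.} In the definition of $\widetilde P_{g,k}$, replace
$\theta_c$ by $\theta_ce^{ct}$, allow $c=0$ with the weight $-t$, and
multiply by $e^{t\sum b_j}$. By~(\ref{Eq:string}) the derivative in $t$
vanishes, except for $(g,k)=(1,0)$, where it is $-P_{1,1}(0)=1/24$.

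At $t=u$ the weights add up to zero. So each additional point carries
the class $(1-X)\psi+X{\cal T}(\psi)$. In the stable case, the dilaton
equation sums the terms linear in $\psi$ and gives the formula. For
$g=0$, $k\leq2$, all terms with $k+l\geq3$ vanish by dimension. For
$(1,0)$ only the integrals
$\int_{\oM_{1,l}}\psi_1\cdots\psi_l=(l-1)!/24$ remain. \qed

\bigskip

From now on the series $G$ are evaluated at $z=z(q)$. Put
$$
f_0=b^{-1}+\kappa\delta,\qquad\hN=1+G_x(1,f_0)=N(1+\kappa Q).
$$

\begin{proposition}\label{Prop:trees}
We have
\begin{gather}
u=B+\kappa Q,\qquad XN=1-\kappa E,\qquad D\ln z=\hN/X,\label{Eq:ode}\\
{\cal T}(\psi)=\sum_{j\geq0}\Bigl(G_x(1,b^j)+\frac\kappa X\,
G_x(\delta,b^j)\Bigr)\psi^{j+2},\label{Eq:T}\\
D^2H_0=G_x^\odd(f_0,f_0).\label{Eq:H0}
\end{gather}
\end{proposition}

\paragraph{Proof.} Let $\Omega={\rm diag}(xw_bz^b)$, and let $\cal C$
be the matrix $1/(b+c)$. Equation~(\ref{Eq:theta}) reads
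$M=\Omega(f_0-{\cal C}M)$. Thus
$$
\sum_bM_bf(b)=-G_{-x}(f_0,f)
$$
for every sequence $f$. Taking $f=b^{-1}$ gives $u$, and $f=1$ gives
$G_{-x}(f_0,1)=X-1$. By~(\ref{Eq:II}) with $f_1=f_0$,
$$
\sum_bM_b\,b\,f(b)=X\,G_x(1,f)+\kappa\,G_x(\delta,f).
$$
For $f=b^{-1}$ this is $XN=1-\kappa E$, and for $f=b^j$ it
is~(\ref{Eq:T}).

Put $\eta_b=e^{bu}D\theta_b$. Applying $D$ to~(\ref{Eq:theta}) gives
$\eta=M+\Omega{\cal C}\eta$. Hence
$\eta=(1-(\Omega{\cal C})^2)^{-1}\Omega f_0$, that is,
$\sum\eta_bf(b)=G_x^\odd(f_0,f)$. The definition of $u$ gives
$X\,Du=\sum\eta_b=(\hN-X)/2$, so $D\ln z=1+2Du=\hN/X$.

Finally, $DH_0$ counts trees with one edge chosen with a weight equal
to its degree. Since $\sum_{i\in I_+}\sum_jS_iA_{ij}S_j=x$, we get
$DH_0=\sum b\,\theta_b^2/(xw_b(e^2q)^b)$. Therefore
$$
D^2H_0=\langle\Omega^{-1}M,\,2\eta-M\rangle
=\langle(1+{\cal C}\Omega)^{-1}f_0,\,(1+\Omega{\cal C})\eta\rangle
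=\langle f_0,\eta\rangle.
$$
\qed

\subsection{The generating series in every genus}

\begin{definition}
Take nonzero scalars $\zeta_i$ and series $T_i(\psi)=O(\psi^2)$ for
$i\in I$, a matrix series $V(\psi,\psi')=V(\psi',\psi)^{\sf T}$, and
vector series $L_1(\psi),\dots,L_k(\psi)$. The {\em graph sum}
$\Gr_g(\zeta,T,V;L_1,\dots,L_k)$ runs over stable graphs of genus $g$
with $k$ legs and vertices coloured by $I$, with weights $1/|\Aut|$.
An edge between the colours $i,i'$ carries $V(\psi,\psi')_{ii'}$. The
$j$th leg, at a vertex of colour $i$, carries $L_j(\psi)_i$. At a vertex
of genus $g'$, valency $k'$ and colour $i$, one applies
$$
\zeta_i^{2-2g'-k'}\sum_l\frac1{l!}\int_{\oM_{g',k'+l}}
T_i(\psi_{k'+1})\cdots T_i(\psi_{k'+l})\;(\;\cdot\;)
$$
to the classes on its half-edges. We write $\Gr_g^{\mathbb E}$ if
$c({\mathbb E}^*)$ is inserted in every integral. These sums are finite.
\end{definition}

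\begin{theorem}\label{Thm:exact}
Let $2g-2+k>0$ and $A\chi_j=t_j\chi_j$. Up to an additive constant,
$$
H_g[\chi_1,\dots,\chi_k]=
\Gr_g^{\mathbb E}(XS,{\cal T},{\cal V};{\cal L}_1,\dots,{\cal L}_k),
$$
where $\cal T$ is given by~{\rm(\ref{Eq:T})} for every colour, and
$$
{\cal V}=\sum_{d,d'\geq0}G_A(b^d,b^{d'})\,\psi^d\psi'^{d'},\qquad
{\cal L}_j=N_{t_j}\Bigl(1-\sum_{d\geq0}G_{-t_j}(1,b^d)\,\psi^{d+1}\Bigr)\chi_j.
$$
In genus one,
\begin{equation}\label{Eq:H1}
DH_1=-\frac r{24}\,D(\ln X+u)+\frac{\hN}{4X}\,\tr G_A(1,1).
\end{equation}
\end{theorem}

\paragraph{Proof.} Erase unmarked univalent vertices of genus $0$ as
long as there are any. Summing over the erased trees replaces $P$ by
$\widetilde P$ at the remaining vertices. The two factors $e^{bu}$ at
the ends of an edge turn $(e^2q)^b$ into $z^b$.

Next erase the bivalent vertices of genus $0$, counting legs in the
valency. This leaves a stable graph. Each erased vertex had the weight
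$1/(b+c)$, so the chains between stable vertices add up to $\cal V$.
The chains ending in a leg add up to
$\chi_j+\sum_dG_A(b^{-1},b^d)\chi_j\psi^d$, which is ${\cal L}_j$
by~(\ref{Eq:leg}). The vertices are given by
Proposition~\ref{Prop:dress}. The additive constant comes from the
graph with no ovals.

For $g=1$, $k=0$ the first step leaves either one vertex of genus $1$,
giving $r\widetilde P_{1,0}$, or a cycle of some length $l$, giving
$$
\frac{\tr A^l}{2l}\sum_{b_1,\dots,b_l}
\frac{\prod w_{b_j}z^{b_j}}{(b_1+b_2)\cdots(b_l+b_1)}.
$$
The operator $z\,d/dz$ opens the cycle, and the sum over $l$ becomes
$\frac14\tr G_A(1,1)$. \qed

\begin{example}
For $\lambda=0$ we have $X=1/N$, and (\ref{Eq:I}), (\ref{Eq:ode}),
(\ref{Eq:H0}) give
\begin{equation}\label{Eq:simple}
Dz=z\,N(z)^2,\qquad D^3H_0=\frac{N^4-1}4.
\end{equation}
Thus $H_0=xq+\frac12(x+x^2)q^2+\cdots$. This refines Hurwitz's count
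of rational functions $f$ by the number of ovals of the lemniscate
$|f|=1$.
\end{example}

\subsection{Proof of Theorem~\ref{Thm:asym}}\label{Ssec:proof1}

\paragraph{Step 1: the circle of convergence.} By~(\ref{Eq:ode}),
$$
1+2Du=\frac{N^2(1+\kappa Q)}{1-\kappa E},\qquad
z=qe^{2+2u},\quad\kappa=\lambda e^{-u}.
$$
This is a differential equation for $u(q)$. It is regular wherever
$|z|<1$ and $\kappa E\neq1$, including at $q=0$. In particular $u$
converges near $0$. By~(\ref{Eq:alg}), $N$ has no zeros in the unit
disc, so $\kappa E\neq1$ means $X\neq0$.

Let $q_c$ be the supremum of the $q>0$ at which the series $z$ and
$1-X$ are both less than $1$. Since $u\leq1-X$ coefficientwise, the
series $u,z,X$ converge for $|q|\leq q_c$. The coefficient of $q$ in
$1-X$ and those of $q,q^2$ in $z$ are positive. Hence $|z|<1$ and
$X\neq0$ at each point $q\neq q_c$ of this closed disc. The
differential equation continues $u$ across every such point. By
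(\ref{Eq:H0}) and Theorem~\ref{Thm:exact}, all our generating series
continue with it. At $q_c$ we have $z=1$ or $X=0$; otherwise the same
argument and Pringsheim's theorem would contradict the choice of $q_c$.

\paragraph{Step 2: the two phases.} The functions $E$ and $Q$ are
positive and increasing on $(0,1]$, by~(\ref{Eq:alg})
and~(\ref{Eq:der}). Put $\Lambda(z)=E^{-1}e^{B+Q/E}$.
From~(\ref{Eq:der}),
\begin{equation}\label{Eq:Lambda}
\frac{\dot\Lambda}\Lambda=-\frac{N^2Q}{2E}\Bigl(1+\frac QE\Bigr)<0.
\end{equation}
We define $\lambda_c=\Lambda(1)$. Since
$\lambda=\kappa e^{B+\kappa Q}$ increases with $\kappa$, we have
$\kappa E=1$ exactly when $\lambda=\Lambda(z)$. Thus for
$\lambda\leq\lambda_c$ we have $z(q_c)=1$, and $1-\kappa E$ vanishes
there only if $\lambda=\lambda_c$.

The equation $\lambda=\kappa e^{B+\kappa Q}$ defines $\kappa$ as an
analytic function of $(B,Q)$. So $\kappa$, $u$, $X$ and $q$ extend to
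functions of small complex $\eps$ in sectors. By
Proposition~\ref{Prop:limit}, $N$ and $\hN$ are asymptotic to positive
multiples of $\eps^{-\alpha}$. In the dense phase it follows that
$X\sim{\rm const}\cdot\eps^\alpha$. In the dilute phase
$$
\ln\frac\Lambda{\lambda_c}=-\ln(\kappa E)+\frac QE(1-\kappa E)
\sim\Bigl(1+\frac QE\Bigr)(1-\kappa E).
$$
Integrating~(\ref{Eq:Lambda}) gives
$1-\kappa E\sim\kappa N^2Q\,\eps/(2-4\alpha)$. Put
$$
(\nu,\beta)=\begin{cases}(\alpha,\;0)&\text{in the dense phase},\\
(1-\alpha,\;2-4\alpha)&\text{in the dilute phase},\end{cases}
\qquad\omega=1+\alpha+\nu,
$$
and let $y=\ln(q_c/q)$, so that $dy/d\eps=X/\hN$. In both phases, with
some $X_*,N_*>0$,
\begin{equation}\label{Eq:scal}
X\sim X_*\eps^\nu,\quad\hN\sim N_*\eps^{-\alpha},\quad
y\sim\frac{X\eps}{\omega\hN},\quad
\frac{\eps\kappa\,G_x(1,\delta)}X\to\beta.
\end{equation}
Note that $(3+2\nu)/\omega=2+1/p$.

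We have $d\ln y/d\ln\eps\to\omega>1$. So $\ln\eps\mapsto\ln y$ is
injective far to the left in the strip $|{\rm Im}\ln\eps|<\vartheta$.
For $\vartheta$ close to $\pi/2$ its image contains a half-strip of
half-width greater than $\pi/2$. Together with Step~1, this continues
the generating series to a disc of radius greater than $q_c$ with an
acute sector at $q_c$ removed. Thus asymptotics in $\eps$ translate
into asymptotics of coefficients by the transfer theorem~\cite{FO}.

\paragraph{Step 3: the singular parts.} By~(\ref{Eq:II}),
$$
G_x(\delta,b^{j+1})=-G_x(\delta,1)\,G_{-x}(1,b^j)-G_{-x}(\delta,b^j).
$$
The last term is bounded by the value of $G_x(\delta,b^j)$ at $|z|$. By
induction, $\eps^jG_x(\delta,b^j)/G_x(\delta,1)\to\rho_j(-x)$. So
(\ref{Eq:T}) and~(\ref{Eq:scal}) show that
$\eps^{-1}{\cal T}(\eps\psi)$ tends coefficientwise to the series $T$
defined by
\begin{equation}\label{Eq:Tlim}
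\psi-T(\psi)=\sum_{j\geq0}\rho_j(x)\,\psi^{j+1}
-\beta\sum_{j\geq0}\rho_j(-x)\,\psi^{j+2}.
\end{equation}
Similarly, $\eps{\cal V}(\eps\psi,\eps\psi')$ tends to
$V=\sum V_{jk}\psi^j\psi'^k$, and ${\cal L}_j(\eps\psi)/N_{t_j}$ tends
to $L_j=\sum_d\rho_d(-t_j)\psi^d\chi_j$.

In a stable graph, the number of edges plus $\sum(3g'-3+k')$ equals
$3g-3+k$. Hence all terms without Hodge classes have the same order in
$\eps$, and each degree of a Hodge class costs a factor $\eps$. Up to
the additive constant of Theorem~\ref{Thm:exact},
\begin{equation}\label{Eq:sing}
H_g[\chi_1,\dots,\chi_k]=\frac{\prod N_{t_j}}{X^{2g-2+k}\,\eps^{3g-3+k}}
\bigl(\Gr_g(S,T,V;L_1,\dots,L_k)+o(1)\bigr).
\end{equation}
For $k=0$ and $g\geq2$ this graph sum is positive. Indeed $T$ and $V$
have nonnegative coefficients, the coefficient $T_2=V_{00}(x)+\beta$ of
$\psi^2$ is positive, and $\langle\tau_2^{3g-3}\rangle>0$.

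In genus $0$, differentiate~(\ref{Eq:H0}) by means of~(\ref{Eq:I}). The
derivative $d\kappa/d\eps=\kappa(1-X/\hN)/2$ is bounded, and so are
$G_{\pm x}(\delta,f_0)$ and $G_{-x}(1,f_0)$. The main term is therefore
$\frac14G_x(1,f_0)^2$. In genus $1$ use~(\ref{Eq:H1}). We obtain
\begin{equation}\label{Eq:low}
D^3H_0\sim\frac{\hN^3}{4X},\qquad
DH_1\sim\frac{\hN}{X\eps}\Bigl(\frac{r\nu}{24}+\frac{\tr V_{00}}4\Bigr).
\end{equation}
By~(\ref{Eq:scal}), in every genus $D^3H_g$ is asymptotic to a positive
multiple of $y^{-\gamma-3}$, where $\gamma=(2+\frac1p)(g-1)>-3$. Write
this multiple as $C_g\Gamma(\gamma+3)$ and apply the transfer
theorem. \qed

\section{Minimal models and the Drinfeld--Sokolov hierarchies}
\label{Sec:DS}

\subsection{Givental's formula}

Let $\cal O$ be the quotient of the complexified reflection
representation by~$W$. We use the following facts, due to
Dubrovin~\cite{Dubrovin1,Dubrovin2}.

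The flat coordinates on $\cal O$ are basic invariants, and $\one$ is
the derivative along the invariant of degree $h$. The Euler field
generates dilatations; let $U$ be the operator of multiplication by it.
The grading operator $\mu$ is skew for the flat metric
$\langle\,,\rangle$, and $\mu\phi_j=(\frac{m_j}h-\frac12)\phi_j$. The
equation $\det U=0$ defines the image of the mirrors. At a generic
point the eigenvalues $u_i$ of $U$ are coordinates, and the
$\partial/\partial u_i$ are orthogonal idempotents.

For a linear function $\ell$ on the representation and $v\in\cal O$,
the gradient $\xi_\ell(w)=\nabla\ell(v-w\one)$ satisfies
\begin{equation}\label{Eq:periods}
(U-w)\frac{d\xi_\ell}{dw}=\Bigl(\mu+\frac12\Bigr)\xi_\ell,\qquad
\langle(U-w)\xi_\ell,\xi_{\ell'}\rangle={\rm const}\cdot(\ell,\ell'),
\end{equation}
with a nonzero constant.

At a semisimple point we write vectors and operators in the
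orthonormal basis $\be_i$ of normalized idempotents. When the Euler flow
multiplies the $u_i$ by $\eps$, the matrix of $\mu$ stays the same, and
the coordinates of a flat vector field are multiplied by $\eps^\mu$.
Givental's series $R^{-1}(\psi)=\sum\bar R_j\psi^j$ and
$\cS(\psi)=\sum\cS_j\psi^{-j}$ start with $1$ and satisfy
\begin{equation}\label{Eq:RS}
[\bar R_{j+1},U]=\bar R_j\,(j-\mu),\qquad
j\,\cS_j-[\mu,\cS_j]=U\cS_{j-1}.
\end{equation}

Givental's formula~\cite{Givental}, in the notation of stable graphs
used in~\cite{PPZ}, says the following. Let
$\bq={\mathbf t}-\psi\one$ be a polynomial in $\psi$. Let $v$ be a
semisimple point at which the polynomial part $\bar\bq=[\cS\bq]_+$ has
no constant term. Write
$$
(R^{-1}\bar\bq)_i=-\zeta_i\,(\psi-T_i(\psi)),\qquad T_i=O(\psi^2),
$$
and suppose that all $\zeta_i\neq0$. Then for $2g-2+k>0$ the derivative
of $F_g$ along vectors $\xi_1,\dots,\xi_k$ independent of $\psi$ is
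\begin{equation}\label{Eq:Giv}
\Gr_g\Bigl(\zeta,\,T,\,
\frac{1-R^{-1}(\psi)R^{-1}(\psi')^{\sf T}}{\psi+\psi'};\;
R^{-1}\xi_1,\dots,R^{-1}\xi_k\Bigr).
\end{equation}
For a given bound on the degree, such pairs $(v,\bar\bq)$ form a
connected manifold, and $(v,\bar\bq)\mapsto\bq$ is a local
isomorphism. Thus~(\ref{Eq:Giv}) provides a simultaneous analytic
continuation of the $F_g$.

\subsection{The Coxeter plane}

Let $J$ be the diagonal matrix equal to $1$ on $I_+$ and to $\sqrt{-1}$
on $I_-$, so that $J^2=\sigma$. The point constructed below is known as
the Chebyshev point. Lerche and Warner observed that its algebra
is described by the eigenvectors of $A$, and Zuber~\cite{Zuber} extended
this to the other Coxeter groups. We need the corresponding
description of $\mu$, and give a proof that covers all types at once.

\begin{proposition}\label{Prop:Cox}
There is a semisimple point $v\in\cal O$ at which, for a suitable
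numbering and choice of signs of the $\be_i$,
$$
U=-\sigma/2,\qquad\mu=J^{-1}aJ.
$$
\end{proposition}

\paragraph{Proof.} View the simple roots $\ell_i$ as linear functions.
The Coxeter plane meets the fundamental chamber in a sector of angle
$\pi/h$. One side of the sector lies on exactly the mirrors $\ell_i=0$,
$i\in I_+$, and the other on exactly those with $i\in I_-$. The
reflections of the plane in these sides are induced by elements of
$W$; see~\cite[Sections 3.17--3.19]{Humphreys}.

Parametrize the unit arc of this sector by the angle $\vartheta/h$,
$0\leq\vartheta\leq\pi$. Invariants of $W$ restrict to dihedral
invariants. So those of degree less than $h$ are constant on the arc,
and the last one is an affine function of $\cos\vartheta$. It is not
constant, because the chamber embeds in $\cal O$. After a complex
dilatation, the image of the arc is the segment
$$
v-w\one,\qquad w=-\tfrac12\cos\vartheta,
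$$
for some point $v$.

At the end $w=-1/2$ the stabilizer is generated by the commuting
reflections from $I_+$. So the functions $\ell_i^2$, $i\in I_+$, are
part of a coordinate system there. Each has a simple zero in $w$. The
equations $\ell_i^2(v'-u_i\one)=0$ thus define analytic functions
$u_i(v')$ near $v$, with $u_i(v)=-1/2$ and independent gradients. The
other end gives functions $u_i$, $i\in I_-$, with $u_i(v)=1/2$. These
$r$ functions are the eigenvalues of $U$. By continuity
$U\nabla u_i=u_i\nabla u_i$ at $v$, so all $r$ gradients are
independent. The $u_i$ are therefore coordinates near $v$, and the
$\partial/\partial u_i$ remain orthogonal idempotents at $v$. Hence $v$
is semisimple and $U=-\sigma/2$.

By~(\ref{Eq:RS}), $\mu=[U,\bar R_1]$ anticommutes with $\sigma$. So
$\tilde a=J\mu J^{-1}$ is symmetric and exchanges the blocks $I_+$ and
$I_-$. Let $Y_\ell$ be the vector $J\xi_\ell$ with its two blocks
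multiplied by $\sin\frac\vartheta2$ and $\cos\frac\vartheta2$
respectively. After a common rescaling, (\ref{Eq:periods}) becomes
$$
\frac{dY_+}{d\vartheta}=-\tilde a\,Y_-,\qquad
\frac{dY_-}{d\vartheta}=\tilde a\,Y_+,\qquad
Y_\ell\cdot Y_{\ell'}=\tfrac12(\ell,\ell').
$$
Now $\xi_{\ell_i}=\nabla(\ell_i^2)/2\ell_i$, and $\nabla(\ell_i^2)$ is
proportional to $\be_i$ at the end where $\ell_i$ vanishes. We can
therefore choose the signs of the basis so that
$Y_{\ell_i}(0)=\be_i$ for $i\in I_+$ and $Y_{\ell_j}(\pi)=-\be_j$ for
$j\in I_-$. Then
$Y_{\ell_i}(\vartheta)=(\cos\vartheta\tilde a+\sin\vartheta\tilde a)\be_i$.
The scalar products at $\vartheta=\pi$ give $2\sin\pi\tilde a=A$. The
matrix $\tilde a$ is diagonalizable with spectrum in
$(-\frac12,\frac12)$, so $\tilde a=a$. \qed

\subsection{Proof of Theorem~\ref{Thm:DS}}

Move the point $v$ by the Euler flow so that $U=-\eps\sigma/2$, with
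$\eps>0$. In this proof $X$, $\hN$, $N_t$ and $y$ stand for their
leading terms, which are monomials in $\eps$. In particular
$y=X\eps/(\omega\hN)$.

\paragraph{The $R$-matrix.} We claim that
\begin{equation}\label{Eq:R}
\bar R_j=\eps^{-j}J^{2j-1}\rho_j(A)\,J.
\end{equation}
For these matrices
$[\bar R_{j+1},U]=\eps^{-j}J^{2j-1}\rho_{j+1}^\odd J$, which equals
$\bar R_j(j-\mu)$ by Propositions~\ref{Prop:V} and~\ref{Prop:Cox}. The
solution of~(\ref{Eq:RS}) is unique. Indeed, the $j$th equation
determines the off-diagonal blocks of $\bar R_{j+1}$, and the diagonal
blocks of the next equation determine the rest. This
proves~(\ref{Eq:R}). For $A\chi=t\chi$ it gives
\begin{equation}\label{Eq:Rvec}
\bar R_jJ^{-1}\chi=\eps^{-j}\rho_j(t)J^{2j-1}\chi,\qquad
\bar R_jJ\chi=\eps^{-j}\rho_j(-t)J^{2j+1}\chi.
\end{equation}

\paragraph{A change of signs.} A graph sum does not change if we
multiply $\psi^j$ on each half-edge or leg by $J^{2j+1}$, the
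coefficient of $\psi^d$ in $T$ by $J^{2d-2}$, and $\zeta$ by $J^{-1}$.
Indeed, by the dimension condition a vertex acquires the factor
$J^{8g'-8+4k'}=1$. Apply this to the main term of~(\ref{Eq:sing}), and
put the powers of $X$, $\eps$ and $N_t$ back into the graph sum.

The edge term now has the coefficients
$V'_{jk}=\eps^{-j-k-1}J^{2j+1}V_{jk}J^{2k+1}$. By~(\ref{Eq:R}) and
Proposition~\ref{Prop:V},
$$
V'_{j0}=-\bar R_{j+1},\qquad
V'_{j+1,k}+V'_{j,k+1}=-\bar R_{j+1}\bar R_{k+1}^{\sf T}.
$$
So it is the edge term of~(\ref{Eq:Giv}).

Let $t_j=2\cos(\pi m_j/h)$. By~(\ref{Eq:Rvec}), the leg corresponding to
$\chi_j$ becomes $R^{-1}\phi_j$, where $\phi_j=N_{t_j}J\chi_j$. This
vector has the $\mu$-eigenvalue $\frac{m_j}h-\frac12$, and $N_{t_j}$ is
proportional to $\eps^{m_j/h-1/2}$. Thus $\phi_j$ is a homogeneous flat
vector field that does not depend on $\eps$. This is our choice of
basis.

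Finally, by~(\ref{Eq:Tlim}) and~(\ref{Eq:Rvec}), the new series
$-\zeta_i(\psi-T_i)$ are the coordinates of $R^{-1}\bar\bq$, where
$$
\bar\bq=-X\psi\,J^{-1}S+\frac{\beta X}\eps\,\psi^2JS.
$$

\paragraph{The times.} The vectors $JS$ and $J^{-1}S$ have
$\mu$-eigenvalues $-\alpha$ and $\alpha$, and $U$ sends each of them to
$-\eps/2$ times the other. The spectrum of $\mu$ lies in
$[-\alpha,\alpha]$ and $2\alpha<1$. So the second equation
in~(\ref{Eq:RS}) determines $\cS$, and gives
$$
\cS_1J^{-1}S=-\frac{\eps\,JS}{2+4\alpha},\qquad
\cS_1JS=-\frac{\eps\,J^{-1}S}{2-4\alpha},\qquad
\cS_2JS=\frac{\eps^2JS}{4(2-4\alpha)}.
$$
It follows that $\bar\bq=[\cS\bq]_+$ for
$$
\bq=-\frac{X\eps}{2\omega}\,JS+
\begin{cases}-X\psi\,J^{-1}S&\text{in the dense phase},\\
\beta X\eps^{-1}\psi^2JS&\text{in the dilute phase}.\end{cases}
$$
Up to constant factors, $JS=\eps^\alpha\phi_1$ and
$J^{-1}S=\eps^{-\alpha}\phi_r$. The first term of $\bq$ is thus
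$k_0y\phi_1$, and the second does not depend on $\eps$. We have
obtained the half-line of the theorem.

\paragraph{Conclusion.} By~(\ref{Eq:Giv}), the main term
of~(\ref{Eq:sing}) equals the corresponding derivative of $F_g$ on this
half-line. By~(\ref{Eq:scal}) it is a multiple of $y^{-\gamma}$, since
a mark adds
$$
\frac{1+\nu+\frac12-\frac{m_j}h}\omega=1-\frac{m_j-1}{2p}
$$
to the exponent. The transfer theorem gives~(b), and hence (a) for
$g\geq2$.

For $g=0,1$ apply~(\ref{Eq:Giv}) to the vector
$\xi=-d\bq/dy=\frac12\hN JS$. With $\zeta=XJ^{-1}S$ we find
$$
-\frac{d^3F_0}{dy^3}=\sum_i\frac{\xi_i^3}{\zeta_i}=\frac{\hN^3}{4X}
$$
and, from the two stable graphs of genus $1$ with one leg,
$$
-\frac{dF_1}{dy}=\frac{\hN}{2X\eps}\Bigl(\frac{\tr V_{00}}2
+\frac r{24}\bigl(T_2-V_{00}(-x)\bigr)\Bigr).
$$
Here $T_2-V_{00}(-x)=2\alpha+\beta=2\nu$. Both expressions agree
with~(\ref{Eq:low}). \qed

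\begin{example}
Proposition~\ref{Prop:V} gives $V_{00}=a+a^2$. In types $A$, $D$, $E$
one has $\tr a^2=r(h-2)/(12h)$. Hence
$$
C_1=\frac{r(h-2)}{48(h-1)}\quad\text{(dense)},\qquad
C_1=\frac r{48}\quad\text{(dilute)}.
$$
The dense $A_2$ model gives Zvonkine's value $1/48$. The two
realizations of the Ising model, dense $A_3$ and dilute $A_2$, both
give $1/24$.
\end{example}

\section{Central charge one and beyond}\label{Sec:barrier}

\subsection{Proof of Theorem~\ref{Thm:barrier}}

Here $\lambda=0$, so $X=1/N$ and $\hN=N$.

\paragraph{The case $x=2$.} Only the asymptotics of $N$ is missing.
Let $K_t$ be the operator on $L^2({\mathbb R}_+)$ with kernel
$e^{-(s+t/s+s'+t/s')/2}/(\pi(s+s'))$. McCoy, Tracy and Wu~\cite{MTW}
proved that
$$
\Theta(t)=\frac{\det(1-K_t)}{\det(1+K_t)}
\sim{\rm const}\cdot\sqrt t\,\ln\frac1t,\qquad t\to0.
$$
Expanding in traces and rescaling $s$, we get
$$
\Phi(t):=t\,\frac{d\ln\Theta}{dt}
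=\sum_{l\ {\rm odd}}\pi^{-l}\int\Pi_l(s)\prod_ie^{-t/s_i}\,ds.
$$
This function is decreasing and bounded by $1/2$. We claim that for
some $0<c_1<c_2$ and all $0<\eps\leq1$,
$$
\Phi(c_2\eps)\leq\eps\,G_2^\odd(1,1)\leq\Phi(c_1\eps).
$$
Indeed, $\Phi(c\eps)/\eps$ is obtained from $G_2^\odd(1,1)$ by replacing
the masses $2\pi w_b$ with the measure $e^{-c/s}ds$. For the upper
bound, round $s$ up, and take $c_1$ so small that
$2\pi w_b\leq\int_{b-1}^be^{-c_1/s}ds$ for all $b$. For the lower bound,
round $s\geq1$ down, and move $s<1$ to $1$ at the cost of a factor
$e/s^2$. For large $c_2$ the resulting mass at each $b$ is at most
$2\pi w_b$.

The difference $\Phi(c_1\eps)-\Phi(c_2\eps)$ is integrable against
$d\eps/\eps$. By~(\ref{Eq:der}), $N\,\Theta(c_1\eps)$ therefore has a
positive limit. As in Proposition~\ref{Prop:limit}, we conclude that in
sectors
$$
N\sim\frac{\rm const}{\sqrt\eps\,\ln(1/\eps)},\qquad
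y\sim{\rm const}\cdot\eps^2\ln^2\frac1\eps.
$$
The continuation arguments of Section~\ref{Ssec:proof1} and
formula~(\ref{Eq:sing}) for $k=0$ apply with $\omega=2$, $\beta=0$.
Together with (\ref{Eq:simple}) and~(\ref{Eq:H1}) they give, up to
positive constants,
$$
D^3H_0\sim\frac1{y\ln^2y},\qquad DH_1\sim\frac1y,\qquad
H_g\sim\Bigl(\frac{\ln y}y\Bigr)^{2g-2}\quad(g\geq2).
$$
The transfer theorem completes this case.

\paragraph{The case $x>2$.} For $0<z<1$ the matrix
$K=\bigl(\sqrt{w_bw_cz^{b+c}}/(b+c)\bigr)$ is compact and positive
semidefinite. We have
$G_t(f_1,f_2)=t\langle\tilde f_1,(1-tK)^{-1}\tilde f_2\rangle$, where
$\tilde f(b)=\sqrt{w_bz^b}f(b)$. The top eigenvalue of $K$ is simple,
has a positive eigenvector, and has positive derivative in $z$. It
increases from $0$ to $1/2$, because the constant $\pi$ in Hilbert's
inequality is sharp even on sequences supported far from the origin.
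So it equals $1/x$ at some $z_c<1$.

Thus the series $G_A$ converge for $|z|<z_c$. For positive sequences,
$G_x$ and all entries of $G_A$ have a simple pole at $z_c$ with positive
leading coefficient. Step~1 of Section~\ref{Ssec:proof1} applies with
the disc $|z|<z_c$. Put $\eps=\ln(z_c/z)$. Then
$N\sim{\rm const}/\eps$ and $y\sim{\rm const}\cdot\eps^3$.

For $g\geq2$, a term of the graph sum has at most $3g-3$ factors coming
from $\cal V$ and $\cal T$. The terms with exactly $3g-3$ factors contain
no Hodge class and have a positive sum. So $H_g$ has a pole of order
$5g-5$ in $\eps$. By (\ref{Eq:simple}) and~(\ref{Eq:H1}), $D^3H_0$ and
$DH_1$ have poles of orders $4$ and $3$. The transfer theorem gives the
result. \qed

\subsection{Three kinds of graphs}

We end by comparing the three cases for $\lambda=0$ and a graph with
all weights equal to $1$.

\medskip

{\em Dynkin diagrams.} The form $2-A$ is positive definite. The string
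susceptibility is $-1/(h-1)$, and the constants $C_g$ are governed by
the Drinfeld--Sokolov hierarchy.

\medskip

{\em Affine Dynkin diagrams.} The form $2-A$ is semidefinite. The
susceptibility is $0$, with the logarithmic corrections expected at
central charge~$1$.

\medskip

{\em All other graphs.} The form $2-A$ is indefinite, and the
susceptibility is $1/3$. Durhuus~\cite{Durhuus} found this value at the
transition between pure gravity and branched polymers. For coverings
it holds throughout the range $x>2$.

\end{document}
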